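# Serrin and Gidas–Ni–Nirenberg symmetry without reflections

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Serrin's overdetermined theorem and the Gidas–Ni–Nirenberg theorems for anisotropic (Finsler) elliptic equations with a general nonlinearity, in every dimension. The same proof works in every convex cone, where the results are new even for the Laplacian. Moving planes are replaced by a continuous rearrangement built from optimal transport. It does not increase anisotropic Dirichlet energies, and it decreases them at first order unless the components of all superlevel sets are Wulff balls (or their intersections with the cone).

## 1. Introduction

Let $n\ge2$. Let $H:\mathbb R^n\to[0,\infty)$ be positively $1$-homogeneous. Away from $0$, assume that $H$ is positive, has locally Hölder second derivatives, and satisfies $D^2(H^2)>0$. We do not assume that $H$ is even. Put
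$$N(x)=\max\{-x\cdot\xi: H(\xi)\le1\},\qquad B_r(z)=\{x:N(x-z)<r\},\qquad B_r=B_r(0).$$
The sets $B_r(z)$ are the *Wulff balls*. The model equation is
$$-\operatorname{div}\big(H(Du)^{p-1}DH(Du)\big)=f(u),\qquad 1<p<\infty. \tag{1.1}$$

For the Laplacian, moving planes give radial symmetry of positive solutions for essentially arbitrary $f$. This holds for the overdetermined problem [Se], in a ball [GNN1], and for ground states in $\mathbb R^n$ [GNN2]. Brock [Br] and Brock–Henrot [BH] treated degenerate isotropic operators by continuous Steiner symmetrization. Both methods rely on reflection invariance, which (1.1) lacks.

### Previous results

To our knowledge, the best results without reflections are the following.

* **The overdetermined problem.** Wulff symmetry is known for constant $f$, by Cianchi–Salani [CS], Wang–Xia [WX] and Bianchini–Ciraolo [BC], and in rough domains by Figalli–Zhang [FZ]. Mira [M] addressed equations that have neither symmetries nor a $P$-function. His theorem allows fully nonlinear equations, but it needs $n=2$, a simply connected domain, and a canonical family of convex solutions.
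* **Wulff balls.** Dipierro–Poggesi–Valdinoci [DPV], extending [Li, KP, BFK, Sa], prove symmetry if $f\ge0$ and either $p\ge n$, or $\phi\le f\le\frac{np}{n-p}\phi$ with $\phi$ nonincreasing. For $p=2<n$ this excludes $f(u)=u^q$.
* **The whole space.** Solutions are classified for special nonlinearities, such as the critical power [CFR]. Convex symmetrization [AFTL] applies to minimizers.
* **Convex cones.** The overdetermined problem is solved for constant $f$ [PT, CR]. For the mixed problem in a spherical sector, there are the theorem of [DPV] and the moving-plane theorem of Berestycki–Pacella [BP] for planar sectors. Ciraolo–Pacella–Polvara [CPP] note that symmetry is expected in all convex cones, and show that it can fail in nonconvex ones.

### New results

**Theorem 1.** *Let $f\in C([0,\infty))$. Assume either that $f\ge0$, or that each zero $t_0>0$ of $f$ satisfies $f(t)\le C(t_0-t)^{p-1}$ for $t<t_0$ near $t_0$. (If $p\le2$, every locally Lipschitz $f$ qualifies.) Let $u$ be a bounded positive weak solution of (1.1) in a connected open set $\Omega\subset\mathbb R^n$. Assume one of the following.*

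*(a) $\Omega$ is bounded, and $u\to0$ and $H(Du)\to\kappa$ at $\partial\Omega$, for a constant $\kappa\ge0$.*

*(b) $\Omega$ is a Wulff ball and $u\in W^{1,p}_0(\Omega)$.*

*(c) $\Omega=\mathbb R^n$, $u\to0$ at infinity, and $\limsup_{t\downarrow0}f(t)/t^{p-1}<0$.*

*Then $u(x)=w(N(x-z))$ for some $z$ and some nonincreasing $w$. In case (a), $\Omega$ is a Wulff ball.*

The profile $w$ solves the Euclidean radial ODE, so uniqueness theorems for that ODE transfer. For example, let $p=2$ and $f(u)=u^q-u$ with $q>1$ subcritical. By [K], the positive decaying solution is then unique up to translation, for every $H$.

We deduce Theorem 1 from a more general statement. Let $\Sigma$ be a nonempty open convex cone with vertex $0$; we allow $\Sigma=\mathbb R^n$. Integrals are over $\Sigma$ unless indicated. Let $g\in C^1([0,\infty))$ be strictly convex with $g(0)=g'(0)=0$, and put
$$E(v)=\int g(H(Dv)),\qquad \mathcal A=D(g\circ H),\qquad \beta(r)=rg'(r)-g(r).$$
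The function $\beta$ is continuous and strictly increasing.

A *sector* is a nonempty set $B_r(z)\cap\Sigma$ that equals $B_r(z)\cap(z+\mathcal C)$ for some open convex cone $\mathcal C$. When $\Sigma=\mathbb R^n$, the sectors are the Wulff balls.

Let $f\in C([0,\infty))$. A *solution* is a Lipschitz function $u:\Sigma\to[0,\infty)$, not identically zero and tending to $0$ at infinity, that is $C^1$ in $\Omega=\{u>0\}$ and satisfies
$$\int\mathcal A(Du)\cdot D\eta=\int f(u)\eta \tag{1.2}$$
for all Lipschitz $\eta$ with bounded support that vanish on $\Sigma\setminus\Omega$. This includes the natural Neumann condition on $\partial\Sigma$. Write $\alpha=H(Du)$, $L_\gamma=\{\gamma/2<u<3\gamma\}$, and
$$\mathcal B_\kappa(\gamma)=|\{u>\gamma\}|\,\sup_{L_\gamma}|\beta(\alpha)-\beta(\kappa)|+\frac1\gamma\int_{L_\gamma}|\beta(\alpha)-\beta(\kappa)|\,|x|\,|Du|.$$

**Theorem 2.** *Let $u$ be a solution satisfying one of the following.*

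*(S) $\Omega$ is bounded, and $\alpha(x)\to\kappa\ge0$ as $u(x)\downarrow0$.*

*(D) $\Omega=B_R\cap\Sigma$.*

*(E) $\liminf_{\gamma\downarrow0}\mathcal B_0(\gamma)=0$.*

*Then every component of $\{u>t\}$ is a sector, for every $t>0$.*

*Suppose also that $\Omega$ is connected and that*

*(F) either $f\ge0$, or each zero $t_0>0$ of $f$ satisfies $\int_t^{t_0}f\le\beta(C(t_0-t))$ for $t<t_0$ near $t_0$.*

*Then $u=w(N(x-z))$ with $w$ nonincreasing. In case (S), $\Omega$ is a sector. In case (D), $z=0$.*

Condition (E) is a decay condition. For $g(r)=r^p/p$ it holds, for instance, if $u\asymp|x|^{-m}$ and $Du=O(|x|^{-m-1})$ with $p(m+1)>n$. We do not treat the fully nonlinear equations of [M], the weights and discontinuous $f$ of [DPV], or the measure-theoretic boundary condition of [FZ].

The main tool is the following.

**Theorem 3.** *For $0<s\le\frac12$ there is a volume-preserving and inclusion-preserving map $\mathcal R_s$ on bounded open subsets of $\Sigma$, fixing each $B_R\cap\Sigma$, with the following properties. Let $v\ge0$ be Lipschitz on $\Sigma$ with bounded support, and set*
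$$v_s(x)=\sup\{t>0:x\in\mathcal R_s\{v>t\}\},\qquad\sup\emptyset=0.$$

*(i) $v_s$ is Lipschitz and equimeasurable with $v$. Moreover $\|v_s-v\|_\infty=O(\sqrt s)$ and $\|v_s-v\|_1=O(s)$.*

*(ii) $E(v_s)\le E(v)$.*

*(iii) If $\liminf_{s\downarrow0}(E(v)-E(v_s))/s=0$, then every component of $\{v>t\}$ is a sector, for every $t>0$.*

### Method and credits

Testing a solution against a continuous rearrangement of itself is Brock's strategy [Br, BH]. Our map $\mathcal R_s$ shrinks a set by the factor $1-s$, keeping its mass, and then projects it onto densities at most $1$ for the transport cost $N(x-y)^2$. In the Euclidean case this projection comes from models of crowd motion [MRS]. Its comparison principle and Hele-Shaw limit are studied in [AKY], and a BV estimate is proved in [DMSV].

The key new fact is Lemma 3.1, which says that the projection is compatible with Minkowski addition of Wulff balls. It is modelled on Borell's inequality for the square root of the torsion function [Bo].

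### Notation and standard facts

Put $a=D(H^2/2)$, $A=Da$ and $\Gamma=A^{-1}$. The matrices $A(\xi)$ are $0$-homogeneous and uniformly elliptic. By Legendre duality, $N^2$ is uniformly convex and $C^{1,1}$, and it is $C^2$ away from $0$. For $h=-a(\xi)\neq0$,
$$N(h)=H(\xi),\qquad D(N^2/2)(h)=-\xi,\qquad D^2(N^2/2)(h)=\Gamma(\xi). \tag{1.3}$$
We write $M[h]=Mh\cdot h$, and $K^\varepsilon=(K+B_\varepsilon)\cap\Sigma$ for $K\subset\Sigma$.

A semiconvex function is twice differentiable a.e., and at such points the Hessians of its mollifications converge. Its Hessian vanishes a.e. where its gradient vanishes. If it is touched from above at $x$ by a $C^2$ function, then it is differentiable at $x$ and its gradient satisfies a Lipschitz bound at $x$. This bound is uniform if the touching is uniform. A map with a Lipschitz bound at each point of a set sends null subsets of that set to null sets.

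## 2. Construction of the rearrangement

Fix $s\in(0,\frac12]$, and put $\lambda=1-s$ and $\ell(x,y)=N(x-y)^2/(2s)$. A *potential* is a function
$$\varphi(x)=\max_{(y,R)\in Y}\big(R^2/2-\ell(x,y)\big)_+,\qquad Y\subset\mathbb R^n\times[0,\infty)\text{ compact}.$$
Potentials are semiconvex and compactly supported, and the maximum of two potentials is a potential. Define
$$S_\varphi=\Sigma\cap\{\varphi>0\},\qquad T_\varphi(x)=x+s\,a(D\varphi(x)),\qquad \psi(y)=\min_{x\in\overline\Sigma}\big(\varphi(x)+\ell(x,y)\big).$$
If $\varphi$ is differentiable at $x\in S_\varphi$, then by (1.3) every maximizing $y$ equals $T_\varphi(x)$. Hence
$$\psi(T_\varphi x)=\varphi(x)+\ell(x,T_\varphi x). \tag{2.1}$$
The function $\psi$ is semiconcave. Where it is differentiable, the unique minimizing $x$ is
$$X(y)=y-s\,a(D\psi(y))\in\overline\Sigma.$$
So almost every $y$ has at most one preimage under $T_\varphi$ in $S_\varphi$.

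Let $\mu_\varphi$ be the image under $T_\varphi$ of Lebesgue measure on $S_\varphi$. Almost everywhere in $S_\varphi$, either $D\varphi=0$ and $\nabla T_\varphi=I$, or
$$\nabla T_\varphi=A\,(\Gamma+sD^2\varphi),\qquad \Gamma+sD^2\varphi\ge0,$$
with $A$ and $\Gamma$ evaluated at $D\varphi$. In particular $\nabla T_\varphi$ has nonnegative eigenvalues. Put $J_\varphi=\det\nabla T_\varphi$. After a null set is removed from $S_\varphi$, the area formula gives $\int_GJ_\varphi=|T_\varphi(G)|$ for measurable $G\subset S_\varphi$. This has two consequences.

**(J1)** If $T_\varphi\in K$ and $J_\varphi\ge\lambda^n$ a.e. in $S_\varphi$, then $\mu_\varphi\le\lambda^{-n}1_K$ and $\int_{S_\varphi}J_\varphi\le|K|$.

**(J2)** If $\mu_\varphi=\lambda^{-n}1_K$, then $T_\varphi$ and $X$ are inverse bijections between full-measure subsets of $S_\varphi$ and $K$. Hence $J_\varphi=\lambda^n$ a.e. in $S_\varphi$, and $\det\nabla X=\lambda^{-n}$ a.e. in $K$.

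**Lemma 2.1.** *If $\mu_\varphi\le\mu_{\varphi'}$, then $\varphi\le\varphi'$ in $\Sigma$.*

*Proof.* By (2.1) and the definitions of $\psi$ and $\psi'$,
$$(\psi-\psi')\circ T_\varphi\ge\varphi-\varphi'\ \text{ a.e. in }S_\varphi,\qquad(\psi-\psi')\circ T_{\varphi'}\le\varphi-\varphi'\ \text{ a.e. in }S_{\varphi'}.$$
For $\delta\ge0$ let $G_\delta=\Sigma\cap\{\varphi-\varphi'>\delta\}$ and $U_\delta=\{\psi-\psi'>\delta\}$. Then
$$|G_\delta|\le\mu_\varphi(U_\delta)\le\mu_{\varphi'}(U_\delta)\le|G_\delta|.$$
Thus $G_\delta=T_\varphi^{-1}(U_\delta)$ up to a null set. Using all rational $\delta$, we get $(\psi-\psi')(T_\varphi x)=(\varphi-\varphi')(x)$ for a.e. $x\in G_0$. Such an $x$ minimizes both $\varphi+\ell(\cdot,T_\varphi x)$ and $\varphi'+\ell(\cdot,T_\varphi x)$. So $D\varphi=D\varphi'$ a.e. in $G_0$. Therefore $(\varphi-\varphi')_+$ is constant in $\Sigma$, and it vanishes far from the origin. ∎

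**Lemma 2.2.** *For each nonempty bounded open $K\subset\Sigma$ there is a potential $\varphi_K$, with all centres $y$ in $\overline K$, such that $\mu_{\varphi_K}=\lambda^{-n}1_K$.*

*Proof.* We use the dual method, as in [G]. For $q\in C(\overline K)$ put $\hat q(x)=\max_{y\in\overline K}(q(y)-\ell(x,y))$ and
$$\Phi(q)=\int(\hat q)_+-\lambda^{-n}\int_Kq.$$
Replacing $q$ by $\min_{x\in\overline\Sigma}\big((\hat q)_+(x)+\ell(x,\cdot)\big)$ does not decrease $q$, makes it nonnegative, and leaves $(\hat q)_+$ unchanged in $\Sigma$. For such a $q$ let $M=\max q$. Since $\overline\Sigma+\Sigma\subset\Sigma$, we have $\Phi(q)\ge cM^{1+n/2}-\lambda^{-n}|K|M$. A bound on $M$ also bounds the Lipschitz constant of $q$. By Arzelà–Ascoli there is a minimizer $q\ge0$.

Put $\varphi=(\hat q)_+$ and $Z=\{x\in\Sigma:\hat q(x)=0,\ D\hat q(x)=0\}$. Almost all of $\Sigma\cap\{\hat q=0\}$ lies in $Z$. At $x\in Z$ the maximizer is $y=x$, so $Z\subset\overline K\cap\{q=0\}$. The one-sided derivative of $\Phi$ in a direction $\eta\in C(\overline K)$ is
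$$\int_{\overline K}\eta\,d\mu_\varphi+\int_Z\eta_+-\lambda^{-n}\int_K\eta\ \ge0.$$
Taking $\eta\le0$ and then $\eta\ge0$ gives $\mu_\varphi\le\lambda^{-n}1_K\le\mu_\varphi+1_Z$. Since $T_\varphi$ maps $S_\varphi$ into $\{q>0\}$, we have $\mu_\varphi(Z)=0$. Hence $\lambda^{-n}|K\cap Z|\le|K\cap Z|$, so $|K\cap Z|=0$. The lemma follows. ∎

Set $\varphi_\emptyset=0$, $P_K=\sqrt{2\varphi_K}$, and
$$\mathcal R_sK=\lambda S_{\varphi_K}.$$
Then $|\mathcal R_sK|=|K|$. By Lemma 2.1, $\varphi_K|_\Sigma$ and $\mathcal R_sK$ are uniquely determined and increase with $K$.

Convexity gives $N(h)^2\le N(y)^2/\lambda+N(h-y)^2/s$, with equality at $y=\lambda h$. Hence
$$(r^2-N(h)^2)_+=\max_{N(y)\le\lambda r}\Big(r^2-\frac{N(y)^2}\lambda-\frac{N(h-y)^2}s\Big)_+. \tag{2.2}$$
So $\frac12(r^2-N(x-z)^2)_+$ is a potential, and its map is $x\mapsto z+\lambda(x-z)$. Taking $z=0$ shows that $\mathcal R_s$ fixes $B_R\cap\Sigma$. If $K\subset B_R$, comparison with this potential and with those of small balls inside $K$ gives
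$$K\subset S_{\varphi_K}\subset B_{2R},\qquad P_K\le2R\ \text{ on }\overline\Sigma,\qquad S_{\varphi_K}\subset K^{2R\sqrt s}. \tag{2.3}$$
For the last inclusion, note that a maximizing centre $y\in\overline K$ at $x\in S_{\varphi_K}$ satisfies $\ell(x,y)<\varphi_K(y)\le2R^2$.

## 3. Adding a Wulff ball

Fix $K$, and write $\varphi=\varphi_K$ and $P=P_K$. In $\mathbb R^n\times\mathbb R$ consider
$$\mathcal E=\{(h,m):N(h)^2/s+m^2\le1\},\qquad\mathcal W=\{(h,m):N(h)^2+m^2\le1\},$$
$$\mathcal K=\bigcup_{(y,R)\in Y}\big((y,0)+R\mathcal E\big).$$
The upper height function of $\mathcal K$ is $P$. That of $\rho\mathcal W$ is $\omega(h)=\sqrt{\rho^2-N(h)^2}$.

For $\rho>0$ let $P^\rho$ be the upper height function of $\mathcal K+\rho\mathcal W$, extended by zero, and put $\varphi^\rho=(P^\rho)^2/2$. By (2.2), $\rho\mathcal W$ is a union of sets $(y',0)+R'\mathcal E$. Since $\mathcal E$ is convex, so is $\mathcal K+\rho\mathcal W$. Thus $\varphi^\rho$ is a potential. Clearly
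$$S_{\varphi^\rho}\supset(S_\varphi)^\rho,\qquad P^\rho\ge P+\rho\ \text{ on }S_\varphi. \tag{3.1}$$

**Lemma 3.1.** *Almost everywhere in $S_{\varphi^\rho}$, we have $T_{\varphi^\rho}\in K^{\lambda\rho}$ and $J_{\varphi^\rho}\ge\lambda^n$.*

*Proof.* Let $\varphi^\rho$ be twice differentiable at $x\in S_{\varphi^\rho}$. Write
$$(x,P^\rho(x))=(x_1,P_1)+(x_2,P_2),\qquad(x_1,P_1)\in(y,0)+R\mathcal E,\quad(x_2,P_2)\in\rho\mathcal W,$$
with $(y,R)\in Y$. Then $P_1=P(x_1)$ and $P_2=\omega(x_2)$. The sum is a boundary point, of positive height, of the convex body $(y,0)+R\mathcal E+\rho\mathcal W$. So both summands maximize a common linear function $(h,m)\mapsto m-\xi\cdot h$. By (1.3),
$$P_2=\frac\rho{\sqrt{1+H(\xi)^2}},\qquad x_2=-P_2\,a(\xi),\qquad x_1=y-sP_1\,a(\xi). \tag{3.2}$$
The function $P_1+\omega(\cdot-x_1)$ touches $P^\rho$ from below at $x$. Hence $DP^\rho(x)=\xi$ and
$$T_{\varphi^\rho}(x)=x+s(P_1+P_2)a(\xi)=y+\lambda x_2\in\overline K+B_{\lambda\rho}=K+B_{\lambda\rho}.$$
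This point is a convex combination of $y\in\overline\Sigma$ and $x\in\Sigma$, with positive weight on $x$. So it lies in $\Sigma$, which proves the first claim. For the same reason, $x_1\in\Sigma$ if $P_1>0$.

We turn to the Jacobian. Where $\xi=0$, we have $J_{\varphi^\rho}=1$ a.e. If $\xi\ne0$ and $P_1=0$, the touching from below gives $D^2\varphi^\rho(x)\ge-\Gamma(\xi)$, so $J_{\varphi^\rho}(x)\ge\lambda^n$.

Suppose now that $\xi\ne0$ and $P_1>0$. The function $P$ is semiconvex near $x_1$, and $P^\rho(x)-\omega(x-\cdot)$ touches it from above there. Thus $DP(x_1)=\xi$ and
$$x=x_1+\rho V(DP(x_1)),\qquad V(\xi)=-\frac{a(\xi)}{\sqrt{1+H(\xi)^2}}. \tag{3.3}$$
The right side satisfies a Lipschitz bound at each such touching point $x_1$. After discarding a null set of points $x$, we may therefore assume that $\varphi$ is twice differentiable at $x_1$ and that $J_\varphi(x_1)=\lambda^n$.

Put $\Gamma=\Gamma(\xi)$, $\theta=P_2/(P_1+P_2)$, and
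$$M_1=-P_1D^2P(x_1)=\xi\otimes\xi-D^2\varphi(x_1),\qquad M_2=-P_2D^2\omega(x_2)=\xi\otimes\xi+\Gamma.$$
Expanding $P^\rho(x+h_1+h_2)\ge P(x_1+h_1)+\omega(x_2+h_2)$ to second order gives
$$\big(\xi\otimes\xi-D^2\varphi^\rho(x)\big)[h_1+h_2]\le\frac{M_1[h_1]}{1-\theta}+\frac{M_2[h_2]}\theta.$$
Let $Q=M_2-M_1=D^2\varphi(x_1)+\Gamma$. Take $h_1=(1-\theta)h-\theta k$ and $h_2=\theta(h+k)$. For all $h,k\in\mathbb R^n$ we obtain
$$D^2\varphi^\rho(x)[h]\ge\big((1-\theta)D^2\varphi(x_1)-\theta\Gamma\big)[h]-2\theta\,Qh\cdot k-\theta\Big(M_2+\frac\theta{1-\theta}M_1\Big)[k]. \tag{3.4}$$
The choice $k=0$ gives
$$\Gamma+sD^2\varphi^\rho(x)\ge W:=(1-\theta)\big(\Gamma+sD^2\varphi(x_1)\big)+\theta\lambda\Gamma.$$
Both $\Gamma+sD^2\varphi(x_1)$ and $\lambda\Gamma$ are positive definite with determinant $\lambda^n\det\Gamma$. By concavity of $\det^{1/n}$, we get $\det W\ge\lambda^n\det\Gamma$. Hence $J_{\varphi^\rho}(x)\ge\lambda^n$. ∎

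From now on take $\rho=\varepsilon/\lambda$. Lemmas 3.1 and 2.1, together with (J1) and (3.1), give
$$(\mathcal R_sK)^\varepsilon\subset\mathcal R_s(K^\varepsilon). \tag{3.5}$$
We also need a quantitative version. For bounded open $K\subset K'\subset\Sigma$ define
$$\Delta_{s,\varepsilon}(K,K')=|K^\varepsilon\setminus K'|-|(\mathcal R_sK)^\varepsilon\setminus\mathcal R_sK'|.$$

**Corollary 3.2.** $\displaystyle\Delta_{s,\varepsilon}(K,K')\ge\int_{\Sigma\cap\{\varphi^\rho>\varphi_{K'}\}}(J_{\varphi^\rho}-\lambda^n)\ge0.$

*Proof.* Let $\bar\varphi=\max(\varphi^\rho,\varphi_{K'})$. Its first two derivatives agree a.e. with those of a function attaining the maximum. So $T_{\bar\varphi}\in K^\varepsilon\cup K'$ and $J_{\bar\varphi}\ge\lambda^n$ a.e. in $S_{\bar\varphi}$. By (J1),
$$|K^\varepsilon\cup K'|\ge|\lambda S_{\bar\varphi}|+\int_{\Sigma\cap\{\varphi^\rho>\varphi_{K'}\}}(J_{\varphi^\rho}-\lambda^n).$$
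By (3.1), $\lambda S_{\bar\varphi}\supset(\mathcal R_sK)^\varepsilon\cup\mathcal R_sK'$. Now subtract $|K'|=|\mathcal R_sK'|$. ∎

## 4. The limit $s\to0$

Fix $v$ as in Theorem 3, and put $K_t=\{v>t\}$ for $t>0$. Let $\mathcal V_t$ be the space of functions in $W^{1,2}(\Sigma)$ that vanish a.e. outside $K_t$. The *torsion function* $\tau_t\in\mathcal V_t$ minimizes $\int(\frac12H(D\tau)^2-n\tau)$. Thus
$$\int a(D\tau_t)\cdot D\eta=n\int\eta\qquad(\eta\in\mathcal V_t). \tag{4.1}$$
The map $a$ is Lipschitz and strongly monotone. Weak comparison shows that $\tau_t$ is nonnegative, positive in $K_t$, and nonincreasing in $t$. Difference quotients and the De Giorgi theorem give $\tau_t\in W^{2,2}_{\rm loc}\cap C^1$ in $K_t$, with interior estimates. By Schauder theory, $\tau_t$ is $C^2$ where $D\tau_t\neq0$.

Call $t$ *good* if it is a continuity point of $t\mapsto\int\tau_t$ and is not a local minimum value of $v$. All but countably many $t$ are good.

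**Lemma 4.1.** *If $t$ is good, then $\varphi_{K_t}\to\tau_t$ locally uniformly in $K_t$ as $s\to0$.*

*Proof.* Let $\varphi=\varphi_{K_t}$, and let $\psi$ be its transform. Let $\mathbf v$ be either of the vector fields $a(D\varphi)$ and $-a(D\psi)$. Then $x+s\mathbf v(x)\in\overline\Sigma$ for a.e. $x\in\Sigma$. Apply (J2) and the arithmetic–geometric mean inequality to the nonnegative eigenvalues of $I+s\nabla\mathbf v$. This gives $\operatorname{tr}\nabla\mathbf v\ge b$ a.e. in $\Sigma$, where $b=-n$ for the first field, and $b=n1_{K_t}-\frac ns1_{\Sigma\setminus K_t}$ for the second.

We claim that
$$-\int\mathbf v\cdot D\eta\ge\int b\eta \tag{4.2}$$
for all nonnegative $\eta\in W^{1,2}(\Sigma)$ with bounded support.

Replace $\varphi$ or $\psi$ by its mollifications. The divergences of the resulting fields are uniformly bounded below, because $\varphi$ and $-\psi$ are semiconvex. They converge to $\operatorname{tr}\nabla\mathbf v$ a.e. Fatou's lemma gives (4.2) when $\eta$ has compact support in $\Sigma$.

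If $\Sigma\ne\mathbb R^n$, let $d=\operatorname{dist}(\cdot,\partial\Sigma)$. This function is concave on $\overline\Sigma$, so $\mathbf v\cdot Dd\ge-d/s$. Apply (4.2) to $\eta\min(d/\sigma,1)$. The term containing $Dd$ is at most $s^{-1}\int_{\{d<\sigma\}}\eta$, which tends to $0$ with $\sigma$. This proves the claim.

Fix $0<t'<t$. By (2.3), $S_\varphi\subset K_{t'}$ for small $s$. Compare (4.2) with (4.1), using the test functions $(\tau_t-\psi)_+\in\mathcal V_t$ and $(\varphi-\tau_{t'})_+\in\mathcal V_{t'}$. This gives
$$\tau_t\le\psi\le\varphi\le\tau_{t'}.$$
As $t'\uparrow t$, we have $\tau_{t'}\to\tau_t$ in $L^1$ because $t$ is good. By the interior estimates, the convergence is locally uniform in $K_t$. ∎

Call a good level $t$ *round* if $D^2\tau_t+\Gamma(D\tau_t)=0$ throughout $K_t\cap\{D\tau_t\ne0\}$.

**Lemma 4.2.** *If $t$ is round, every component $U$ of $K_t$ is a sector.*

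*Proof.* The field $a(D\tau_t)$ belongs to $W^{1,2}_{\rm loc}(K_t)$ and has divergence $-n$, so its zero set is null. Hence its derivative is $-I$ a.e. By (1.3), $\tau_t=\frac12(r^2-N(x-z)^2)$ in $U$ for some $z$ and $r$. In particular $U\subset U^*:=B_r(z)\cap\Sigma$.

For $t'>t$, the function $1_U\min\{1,(v-t)_+/(t'-t)\}$ is Lipschitz on $\Sigma$. Multiplying $\tau_{t'}$ by it shows that $1_U\tau_{t'}\in W^{1,2}(\Sigma)$, with gradient $1_UD\tau_{t'}$. These gradients are bounded in $L^2$. Letting $t'\downarrow t$ gives $1_U\tau_t\in W^{1,2}(\Sigma)$.

Dividing by $\frac12(r^2-N(x-z)^2)$ shows that $1_U\in W^{1,2}_{\rm loc}(U^*)$. As $U^*$ is connected, $1_U=1$ a.e. in $U^*$. Thus $v\ge t$ in $U^*$. Since $t$ is not a local minimum value, $v>t$ in $U^*$, and so $U=U^*$.

Finally, (4.1) with $\eta\in C_c^\infty(B_r(z))$ says that
$$(x-z)\cdot D1_\Sigma=0\quad\text{in }B_r(z), \tag{4.3}$$
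in the sense of distributions. Since $\Sigma$ is open and convex, this is equivalent to $U$ being a sector. ∎

**Lemma 4.3.** *Let $t$ be good but not round, and let $K=K_t$. There is $\delta\in(0,1)$ such that, for all small $s$, all $\varepsilon<\varepsilon_0(s)$, and all bounded open $K'$ with $K\subset K'\subset\Sigma$,*
$$\frac{\Delta_{s,\varepsilon}(K,K')}{s\varepsilon}+\big|\Sigma\cap\{P_{K'}-P_K\ge\varepsilon\}\big|\ge\delta^2.$$

*Proof.* Write $\tau=\tau_t$, $\varphi=\varphi_K$ and $P=P_K$. The positive constants $c,C,\Lambda$ below do not depend on $s$, $\varepsilon$ or $K'$.

*Step 1: a contact set of definite measure.* We use the Alexandrov–Jensen argument. At some $x_0\in K$ with $D\tau(x_0)\ne0$, the matrix $D^2\tau+\Gamma(D\tau)$ is nonzero. Its product with $A(D\tau)$ has trace zero by (4.1). So there are a unit vector $e$ and $\delta_0>0$ with $(D^2\tau+\Gamma(D\tau))(x_0)[e]=-3\delta_0$.

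Put $\chi=\tau+\frac{\delta_0}2|x-x_0|^2$. Choose a closed Euclidean ball $O\subset K\cap\{D\tau\ne0\}$ of small radius $r$ about $x_0$, and a small $\sigma\in(0,\delta_0r/16)$, such that
$$D\chi+\zeta\ne0,\qquad\big(D^2\chi+\Gamma(D\chi+\zeta)\big)[e]\le-\delta_0\qquad\text{on }O,\text{ for all }|\zeta|\le\sigma.$$
Let $G$ be the compact set of points at which $\varphi-\chi-\zeta\cdot x$ attains its maximum over $O$ for some $|\zeta|\le\sigma$. For $x_1\in G$, comparison with $x_0$ gives
$$\tfrac{\delta_0}2|x_1-x_0|^2\le2\|\varphi-\tau\|_{L^\infty(O)}+\sigma r.$$
By Lemma 4.1, $|x_1-x_0|<r/2$ when $s$ is small. Therefore $D\varphi(x_1)=D\chi(x_1)+\zeta$, and
$$\varphi(x')\le\varphi(x_1)+D\varphi(x_1)\cdot(x'-x_1)+C|x'-x_1|^2\qquad(x'\in O). \tag{4.4}$$
It follows that $D\varphi$ is Lipschitz on $G$, with a constant that may depend on $s$.

Almost everywhere on $G$ we have $D^2\varphi\le D^2\chi$ and, as in Lemma 4.1, $\operatorname{tr}(AD^2\varphi)\ge-n$. Consequently, a.e. on $G$,
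$$|D^2\varphi|+P+P^{-1}+|DP|\le C,\qquad\big(D^2\varphi+\Gamma(D\varphi)\big)[e]\le-\delta_0. \tag{4.5}$$
The map $D\varphi-D\chi$ sends $G$ onto $\{|\zeta|\le\sigma\}$. The area formula and (4.5) give $|G|\ge c$.

*Step 2: a gain in the Jacobian.* Fix $s$, and let $\rho=\varepsilon/\lambda$ be small. The map (3.3) is then a small Lipschitz perturbation of the identity on $G$. Its image $G'$ lies in $K$, and $|G'|\ge|G|/2$.

Let $x=x_1+x_2\in G'$ be the image of $x_1\in G$, and put $\xi=DP(x_1)$. Concavity of the square root, (4.4), and the uniform convexity of $N^2$ give
$$P(x_1+h)\le P(x_1)+\xi\cdot h+C|h|^2,\qquad\omega(x_2-h)\le\omega(x_2)-\xi\cdot h-c|h|^2/\rho$$
whenever $N(x_2-h)\le\rho$. For small $\rho$, therefore, $P^\rho(x)=P(x_1)+\omega(x_2)$. So (3.4) holds with this $x_1$, for a.e. $x\in G'$.

By (3.2) and (4.5), we have $c\rho\le\theta\le\frac12$, $M_2+\frac\theta{1-\theta}M_1\le\Lambda I$, and $\operatorname{tr}Q^2\ge\delta_0^2$. Taking $k=-Qh/\Lambda$ in (3.4) gives
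$$\Gamma+sD^2\varphi^\rho(x)\ge W+s\theta Q^2/\Lambda.$$
Here $0<W\le CI$ and $\det W\ge\lambda^n\det\Gamma$. For $M\ge0$ we have $\det(W+M)\ge\det W\,(1+\operatorname{tr}(W^{-1}M))$. Hence there is $\delta\in(0,1)$, independent of $s$ and $\varepsilon$, with
$$|G'|\ge\delta,\qquad J_{\varphi^\rho}\ge\lambda^n+\delta s\varepsilon\quad\text{a.e. on }G'.$$

*Step 3.* Let $Z=\Sigma\cap\{P_{K'}-P_K\ge\varepsilon\}$. By (3.1), $\varphi^\rho>\varphi_{K'}$ on $G'\setminus Z$. Corollary 3.2 gives $\Delta_{s,\varepsilon}(K,K')\ge\delta s\varepsilon(\delta-|Z|)$, which implies the lemma. ∎

## 5. Proof of Theorem 3

**(i)** The set $\{v_s>t\}=\bigcup_{t'>t}\mathcal R_sK_{t'}$ has measure $|K_t|$. So $v_s$ and $v$ are equimeasurable, and $\{v_s>t\}$ is a full-measure subset of $\mathcal R_sK_t$.

With $L=\|H(Dv)\|_\infty$ we have $K_t^\varepsilon\subset K_{t-L\varepsilon}$ for $t>L\varepsilon$. By (3.5), $(\mathcal R_sK_t)^\varepsilon\subset\mathcal R_sK_{t-L\varepsilon}$. Hence $v_s$ is Lipschitz.

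By (2.3), $v(x/\lambda)\le v_s(x)\le v(x)+C\sqrt s$. Since $\int v_s=\int v$, this also gives $\|v_s-v\|_1=2\int(v-v_s)_+=O(s)$.

**(ii)** For $k>0$ put $e_k(v)=\int(H(Dv)-k)_+$. Then
$$E(v)=\int_0^\infty e_k(v)\,dg'(k). \tag{5.1}$$
Let $v^\varepsilon(x)=\sup\{v(y):y\in\Sigma,\ N(x-y)<\varepsilon\}$. Then $\{v^\varepsilon>t\}=K_t^\varepsilon$, and $(v^\varepsilon-v)/\varepsilon\to H(Dv)$ boundedly a.e. Hence
$$e_k(v)=\lim_{\varepsilon\downarrow0}\frac1\varepsilon\int(v^\varepsilon-v-k\varepsilon)_+=\lim_{\varepsilon\downarrow0}\frac1\varepsilon\int_{k\varepsilon}^\infty|K_t^\varepsilon\setminus K_{t-k\varepsilon}|\,dt.$$
The same formula holds for $v_s$. In it we may replace $\{v_s>t\}$ by $\mathcal R_sK_t$, in which it is dense and of full measure. Thus
$$e_k(v)-e_k(v_s)=\lim_{\varepsilon\downarrow0}\frac1\varepsilon\int_{k\varepsilon}^\infty\Delta_{s,\varepsilon}(K_t,K_{t-k\varepsilon})\,dt\ \ge0 \tag{5.2}$$
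by Corollary 3.2. Now (ii) follows from (5.1).

**(iii)** Write $P_t=P_{K_t}$. This function is nonincreasing in $t$. Chebyshev's inequality and (2.3) give
$$\int_{k\varepsilon}^\infty\big|\Sigma\cap\{P_{t-k\varepsilon}-P_t\ge\varepsilon\}\big|\,dt\le\frac1\varepsilon\int_\Sigma\int_0^{k\varepsilon}P_t\,dt\,dx\le Ck, \tag{5.3}$$
where $C$ is independent of $s$, $k$ and $\varepsilon$.

Suppose that the good levels that are not round form a set of positive outer measure. Then for some $j$, those among them with $\delta>1/j$ in Lemma 4.3 have outer measure $m>0$. Apply Lemma 4.3 with $K'=K_{t-k\varepsilon}$. Use Fatou's lemma in $t$, first as $\varepsilon\to0$ and then as $s\to0$. By (5.2) and (5.3),
$$\liminf_{s\downarrow0}\frac{e_k(v)-e_k(v_s)}s\ge\Big(\frac m{j^2}-Ck\Big)_+.$$
Since $g'$ is strictly increasing, (5.1) and Fatou's lemma give $\liminf_{s\downarrow0}(E(v)-E(v_s))/s>0$. This contradicts the hypothesis.

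So almost every level is round, and Lemma 4.2 applies to it. For arbitrary $t>0$, choose round levels $t_j\downarrow t$. Each component of $K_t$ is then a bounded increasing union of sectors. The centre of a sector lies in its closure, so the centres and radii converge along a subsequence. Condition (4.3) passes to the limit. Hence the union is a sector. ∎

## 6. Proof of Theorem 2

Let $F(t)=\int_0^tf$ and $K_t=\{u>t\}$. These sets are bounded for $t>0$, so $u_s$ is defined as in Theorem 3.

### Step 1. The components of the superlevel sets are sectors

*Case (D).* Here $u_s$ vanishes outside $\Omega$. Convexity and (1.2) give $E(u_s)-E(u)\ge\int f(u)(u_s-u)$. By Theorem 3(i) and the continuity of $f$,
$$\int f(u)(u_s-u)=\int\big(F(u_s)-F(u)\big)+o(1)\|u_s-u\|_1=o(s). \tag{6.1}$$
So Theorem 3(iii) applies to $u$.

*Cases (S) and (E).* In case (E) put $\kappa=0$. We first check that $\liminf_{\gamma\downarrow0}\mathcal B_\kappa(\gamma)=0$ in case (S) as well. Testing (1.2) with $\min\{(u-\gamma/2)_+,5\gamma/2\}$ gives $\int_{L_\gamma}\alpha g'(\alpha)\le C\gamma$. On $L_\gamma$ we have $|\beta(\alpha)-\beta(\kappa)|\le o(1)g'(\alpha)$ as $\gamma\to0$. This is clear if $\kappa>0$, and follows from $\beta(\alpha)\le\alpha g'(\alpha)$ if $\kappa=0$. Both terms of $\mathcal B_\kappa(\gamma)$ therefore tend to zero.

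Convexity gives $g(H(\zeta))\ge\mathcal A(\xi)\cdot\zeta-\beta(H(\xi))$, with equality when $\zeta=\xi$. So every test function $\eta\ge0$ satisfies
$$E(\eta)\ge\int f(u)\eta-\int_{\{\eta>0\}}\beta(\alpha). \tag{6.2}$$
Equality holds for $(u-t)_+$, and for its restriction to any component of $K_t$.

Put $\mathcal D(t,s)=E((u-t)_+)-E((u_s-t)_+)$. The rearrangement commutes with truncation. So Theorem 3(ii), applied to the functions $\min\{(u-t)_+,t'-t\}$, shows that $\mathcal D$ is nonnegative and nonincreasing in $t$.

Fix $\gamma>0$, let $t\in[\gamma,2\gamma]$, and put $b=\beta(\alpha)-\beta(\kappa)$. For small $s$, the function $(u_s-t)_+$ is a test function. By (6.2) and $|\mathcal R_sK_t|=|K_t|$,
$$\mathcal D(t,s)\le\int f(u)\big[(u-t)_+-(u_s-t)_+\big]+\int_{\mathcal R_sK_t\setminus\lambda K_t}b+\Big(\int_{\lambda K_t}b-\int_{K_t}b\Big).$$
We estimate the three terms.

* The first is $o(s)$, uniformly in $t$. This follows as in (6.1), with $F(\max(\cdot,t))$ in place of $F$.
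* By (2.3), the set $\mathcal R_sK_t\setminus\lambda K_t$ lies in $L_\gamma$ for small $s$. Its measure is $(1-\lambda^n)|K_t|\le ns|K_\gamma|$.
* Let $h=\min\{(u-\gamma)_+,\gamma\}$. The average of the third term over $t\in[\gamma,2\gamma]$ is
$$\frac1\gamma\int b\,\big(h(x/\lambda)-h(x)\big)\,dx=\frac s\gamma\int b\;x\cdot Dh\,dx+o(s).$$

For every $t_0>2\gamma$ we conclude that $\limsup_{s\downarrow0}\mathcal D(t_0,s)/s\le n\mathcal B_\kappa(\gamma)$. Let $\gamma\to0$ along a suitable sequence, and apply Theorem 3(iii) to $(u-t_0)_+$. Since $t_0>0$ is arbitrary, this proves the first assertion of Theorem 2.

### Step 2. Near a noncritical point the sectors are concentric

We use three elementary facts about a sector $B\cap\Sigma=B\cap(z+\mathcal C)$, where $B=B_r(z)$.

* We have $z\in\overline\Sigma$, and every hyperplane supporting $\Sigma$ at a point of $B$ contains $z$.
* The set $\Sigma\cap\partial B$ has full measure in $(z+\mathcal C)\cap\partial B$. Indeed, at any remaining point the tangent plane of $\partial B$ supports $\Sigma$, so it passes through $0$. Such points form a null set.
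* An open piece of $\partial B$ determines $z$ and $r$, because the normal at $x$ determines $(x-z)/r$.

Let $x_0\in\Omega$ with $Du(x_0)\ne0$, and put $t_0=u(x_0)$. Choose a neighbourhood $O$ of $x_0$ and an open interval $I\ni t_0$ such that, for $t\in I$, the set $O\cap\{u>t\}$ is one side of a $C^1$ graph. Let $U_t=B(t)\cap\Sigma$ be the component of $K_t$ containing it, where $B(t)=B_{r(t)}(z(t))$.

By the third fact and compactness, $(z(t),r(t))$ is continuous at $t_0$. Choose $n+1$ curves $x_i(t)$ of class $C^1$ in $O$, with $u(x_i(t))=t$, such that the vectors $DN(x_i(t_0)-z(t_0))$ are affinely independent. The implicit function theorem, applied to $N(x_i(t)-z)=r$, shows that $z(t)$ and $r(t)$ are $C^1$ after shrinking $I$.

Let $x=z(t)+r(t)y\in\Sigma\cap\partial B(t)$. Differentiating $u(z(t)+r(t)y)=t$, and using $Du(x)=-\alpha(x)DN(y)$, gives
$$\frac1{\alpha(x)}=-r'(t)-z'(t)\cdot DN(y). \tag{6.3}$$

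Shrink $I$ so that each ball $B(t)$ contains all the centres. Fix $t_1<t$ in $I$, and put $e=z'(t)$. A hyperplane supporting $\Sigma$ at a point of $B(t_1)$ also supports it at $z(t_1)$. It therefore contains all the centres, and is parallel to $e$. So $\Sigma$ is invariant in the direction $e$ inside $B(t_1)$. Moreover $\overline{U_t}\subset B(t_1)$, because $u=t_1$ on $\overline{U_{t_1}}\cap\partial B(t_1)$ by the second fact.

Let $\eta=(u-t)_+1_{U_t}$. For small $|\sigma|$, its translate $\eta(\cdot-\sigma e)$ is thus a test function with the same energy. By (6.2) and its equality case,
$$\int_{U_t+\sigma e}\beta(\alpha)-\int_{U_t}\beta(\alpha)\ge\int f(u)\big(\eta(\cdot-\sigma e)-\eta\big)=o(\sigma).$$
The last equality holds because $f(u)\partial_e\eta=\partial_e\big(F(t+\eta)-F(t)\big)$ has integral zero. Both signs of $\sigma$ are allowed. With $\nu$ the outer unit normal of $B(t)$, we obtain
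$$\int_{\Sigma\cap\partial B(t)}\beta(\alpha)\,e\cdot\nu=0.\qquad\text{Also}\quad\int_{\Sigma\cap\partial B(t)}e\cdot\nu=0, \tag{6.4}$$
since translation preserves volume.

Suppose $e\ne0$. Then $e\cdot\nu$ takes both signs, so (6.3) gives $r'(t)<0$. By (6.3) again, $\beta(\alpha)-\beta(-1/r'(t))$ has the same sign as $e\cdot\nu$. This contradicts (6.4).

So $z(t)$ is a constant $z$, and $r'<0$. In other words, for radii $r$ near $r(t_0)$:

$(*)$ $u=w(r)$ on $\Sigma\cap\partial B_r(z)$, where $w$ is $C^1$ and $w'(r)<0$, and $B_r(z)\cap\Sigma$ is a component of $K_{w(r)}$.

### Step 3. Continuation to the centre

Assume (F). We show that $u$ is a nonincreasing function of $N(x-z)$ in all of $U_{t_0}$. Let $(r_1,r(t_0)]$ be the maximal interval on which $(*)$ holds. If $r_1=0$, we are done.

Suppose $r_1>0$. Put $t_1=w(r_1)$ and $U=B_{r_1}(z)\cap\Sigma$. Then $u\ge t_1$ in $U$. Also $w'(r_1)=0$, since otherwise Step 2 would extend the interval. Radial test functions in (1.2) give
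$$n|\mathcal C\cap B_1|\,r^{n-1}g'(-w'(r))=\int_{B_r(z)\cap\Sigma}f(u)\qquad(r_1\le r\le r(t_0)). \tag{6.5}$$
In particular $\int_Uf(u)=0$.

If $f\ge0$, then $f(u)=0$ in $U$. Testing with $(u-t_1)1_U$ shows that $u\equiv t_1$ in $U$, and we are done.

Otherwise the second alternative in (F) holds. The left side of (6.5) is positive for $r>r_1$, so $f(t_1)\ge0$. Testing with $\eta=1_U\min\{(u-t_1)/\delta,1\}$ gives $\int f(u)\eta\ge0$, and hence $\int_Uf(u)(1-\eta)\le0$. For small $\delta$ this rules out $f(t_1)>0$. So $f(t_1)=0$.

Put $y=g'(-w')$. By (6.5), $y$ is $C^1$ and $y'\le f(w)$. We have $\beta(-w')=g^*(y)$, where $g^*$ is the Legendre transform of $g$, and $(g^*)'(y)=-w'$. Thus $(\beta(-w'))'\le-(F(w))'$. For $r>r_1$ close to $r_1$, it follows that
$$\beta(-w')\le F(t_1)-F(w)\le\beta\big(C(t_1-w)\big).$$
So $-w'\le C(t_1-w)$. Gronwall's inequality gives $w\equiv t_1$ near $r_1$, which contradicts $(*)$.

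### Step 4. Exhaustion

Let $G\subset\Omega$ be compact and connected. Take a ray $x(\sigma)$, $\sigma\ge0$, in $\Sigma$ starting at a point of $G$. The function $m(\sigma)=\min_{[0,\sigma]}u(x(\cdot))$ is Lipschitz and tends to $0$. So there is $\sigma$ with $0<m(\sigma)<\min_Gu$ and $m'(\sigma)<0$.

At $x_0=x(\sigma)$ we have $u(x_0)=m(\sigma)$ and $Du(x_0)\ne0$, and $u>u(x_0)$ on the earlier part of the ray. The sector associated with $x_0$ in Step 2 therefore contains $G$. By Step 3, $u$ is radial and nonincreasing in that sector.

Apply this to an increasing sequence of compact connected sets exhausting $\Omega$. The resulting sectors are intersecting components of superlevel sets, so they are nested. They have a common centre $z$, because $u$ is radial and nonincreasing in each. Hence $u=w(N(x-z))$, and $\Omega$ is a sector if it is bounded. In case (D), $z=0$ because $\Sigma\cap\partial\Omega$ determines the centre. ∎

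## 7. Proof of Theorem 1

Take $\Sigma=\mathbb R^n$ and $g(r)=r^p/p$. Then $\beta(r)=(1-1/p)r^p$, and the hypothesis on $f$ implies (F). Bounded weak solutions of (1.1) have locally Hölder gradients, with uniform interior estimates [T]. In case (b) this holds up to the boundary [Lb]. In each case, therefore, the extension of $u$ by zero is a solution in the sense of Theorem 2. Case (a) gives (S), and case (b) gives (D).

In case (c), there is $m>0$ with $f(u)\le-mu^{p-1}$ outside a large ball. If $\mu>0$ and $(p-1)\mu^p\le m$, then $\bar u=Me^{-\mu N(x)}$ satisfies
$$-\operatorname{div}\mathcal A(D\bar u)=(\mu\bar u)^{p-1}\Big(\frac{n-1}{N(x)}-(p-1)\mu\Big)\ge-m\bar u^{p-1}\qquad(x\neq0).$$
Choose $M$ so that $\bar u\ge u$ on that ball. Testing with $(u-\bar u-\delta)_+$ and letting $\delta\to0$ gives $u\le\bar u$.

Since $u\ge0$ and $Du$ is uniformly Hölder continuous, $|Du|\le Cu^\vartheta$ for some $\vartheta>0$. For small $\gamma$ we thus have $|Du|\le C\gamma^\vartheta$ on $L_\gamma$, and $|x|\le C|\log\gamma|$ on $\{u>\gamma/2\}$. The test function used for (S) in Step 1 gives $\int_{L_\gamma}\beta(\alpha)\le C\gamma|\log\gamma|^n$. Hence
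$$\mathcal B_0(\gamma)\le C\gamma^\vartheta|\log\gamma|^{n+1}\to0,$$
so (E) holds. Theorem 2 now applies in all three cases. ∎
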